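\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[left=2cm,right=2cm,bottom=3cm,top=3cm]{geometry}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{claim}{Claim}[theorem]

\DeclareMathOperator{\iso}{Iso}
\DeclareMathOperator{\age}{Age}
\DeclareMathOperator{\Emb}{Emb}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\re}{Re}
\newcommand{\cF}{\mathcal F}
\newcommand{\hF}{\widehat{\mathcal F}}
\newcommand{\F}{\mathbb F}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\G}{\mathbb G}
\newcommand{\E}{\mathbb E}
\newcommand{\Sp}{\mathbb S}
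\newcommand{\vep}{\varepsilon}
\newcommand{\nrm}[1]{\|#1\|}

\begin{document}

\title{The Ramsey classes of Banach spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the closed hereditary classes of finite-dimensional Banach spaces, of unbounded dimension, that have the joint embedding property and the approximate Ramsey property. They are the class of all spaces and, for $1\le p<\infty$ with $p\ne4,6,8,\dots$, the class of subspaces of $L_p$. We also prove that the Gurarij space and these $L_p$ are the only separable infinite-dimensional Fra\"iss\'e Banach spaces with an amenable isometry group, and that the Gurarij space and $L_1$ are the only real ones of trivial type. This solves the classification problem of Ferenczi, Lopez-Abad, Mbombo and Todorcevic in both cases. The stable approximate Ramsey property holds only for the Euclidean spaces and for the class of all spaces.

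The proofs rest on a dichotomy: either an amalgamation class contains every finite-dimensional space, or no translation decreases uniformly the norms of a normalized $1$-unconditional sequence.
\end{abstract}

\maketitle

\section{Introduction}

A topological group is \emph{extremely amenable} when each of its continuous actions on a nonempty compact space fixes a point. It is \emph{amenable} when this is true of its affine actions on nonempty compact convex sets. For the automorphism group of a homogeneous structure, extreme amenability amounts to a Ramsey property of the finitely generated substructures. This is the Kechris--Pestov--Todorcevic (KPT) correspondence \cite{KPT}, which Melleray and Tsankov extended to metric structures \cite{MT}. Given a kind of structure, one would therefore like to list all of its Ramsey classes. For graphs such a list was obtained by Ne\v{s}et\v{r}il \cite{Nes}.

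For Banach spaces two sources of examples are known. The first is concentration of measure. It gives the extreme amenability of the isometry group of the Hilbert space \cite{GM} and of $L_p=L_p[0,1]$ \cite{GP}. When $p\ne4,6,8,\dots$ the space $L_p$ is approximately ultrahomogeneous \cite{Lus}, so its finite-dimensional subspaces have the approximate Ramsey property. The second is the Dual Ramsey Theorem. Barto\v{s}ov\'a, Lopez-Abad, Lupini and Mbombo \cite{BLLM} deduced from it the approximate Ramsey property of the class of all finite-dimensional spaces, and hence the extreme amenability of the isometry group of the Gurarij space $\G$.

These are also the only known separable infinite-dimensional \emph{Fra\"iss\'e} Banach spaces. The notion is due to Ferenczi, Lopez-Abad, Mbombo and Todorcevic, who asked whether there are others \cite[Problem 2.9]{FLMT}. The question is recorded as open in \cite{dRF}. It is known that $\G$ is the only example of trivial cotype \cite[Proposition 2.13]{FLMT}, and Ferenczi and Lopez-Abad showed that an example of nontrivial type has a complemented Hilbertian subspace \cite{FL}. Weaker forms of homogeneity are satisfied by many more spaces, such as most of the spaces $L_p(L_q)$ \cite{CRD} and some Orlicz spaces \cite{dRF}.

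In this paper we show that the two sources exhaust the closed hereditary Ramsey classes, over the real and over the complex numbers. In the presence of amalgamation it is even enough to assume the Ramsey property for colorings of vectors. On the dynamical side amenability suffices: a separable infinite-dimensional Fra\"iss\'e space with an amenable isometry group is $\G$ or some $L_p$. In two cases no assumption on the group is needed. If the space is real and has trivial type then it is $L_1$ or $\G$, and if it contains $\ell_p$ for some $p=4,6,8,\dots$ then it is $\G$. We also determine the classes with the stable Ramsey property of \cite{BLLM}, which answers \cite[Problem 2.6]{FLMT} for amenable groups.

We do not settle \cite[Problem 2.9]{FLMT} in full. Our results show that it is equivalent to the question whether the isometry group of every separable Fra\"iss\'e space is amenable.

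The argument has three steps. First, if a single translation decreases uniformly the norms of a $1$-unconditional sequence, then repeated amalgamation produces the spaces $\ell_\infty^n$. This uses the blocking argument of James \cite{Jam} and a fixed point theorem of Giordano and Pestov \cite{GP}. Second, we apply this to independent random vectors in a class that is closed under $\ell_p$-sums. We find that the function representing a norm under the $p$-cosine transform cannot take negative values, so that the norm embeds into $L_p$. Third, we obtain closure under $\ell_p$-sums from amenability, by combining Krivine's theorem \cite{Kri} with a variance bound for sums of independent vectors.

Section \ref{s:amalg} contains the definitions, the main statements and the first step. The second step is carried out in Section \ref{s:sums}. In Section \ref{s:ramsey} we make the third step, complete the classification, and treat the stable Ramsey property. Spaces of trivial type are the subject of Section \ref{s:type}.

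\section{Amalgamation classes of Banach spaces}\label{s:amalg}

We first fix the terminology and state the results. We then prove the dichotomy on which all of them depend.

\subsection{Ramsey classes and Fra\"iss\'e spaces}

The scalar field $\F$ is $\R$ or $\mathbb C$. We write $\Emb(X,Y)$ for the set of linear isometric embeddings of $X$ into $Y$, with the operator norm distance. We write $\Emb_\delta(X,Y)$ for the set of contractions $T$ such that $\nrm{Tx}\ge\nrm x/(1+\delta)$ for all $x$. The class of finite-dimensional spaces that embed isometrically into $E$ is $\age(E)$. The group $\iso(E)$ of surjective linear isometries carries the strong operator topology.

\begin{definition}
A \emph{closed age} is a class $\cF$ of finite-dimensional Banach spaces that contains spaces of every dimension, is closed under isometries, subspaces and Banach--Mazur limits, and in which any two members embed isometrically into a third. It is \emph{proper} when it omits some finite-dimensional space.
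\begin{enumerate}[a)]
\item A closed age $\cF$ is an \emph{amalgamation class} when for all $X,Y,Z\in\cF$, $\gamma\in\Emb(X,Y)$, $\eta\in\Emb(X,Z)$ and $\vep>0$ there are $V\in\cF$, $I\in\Emb(Y,V)$ and $J\in\Emb(Z,V)$ with $\nrm{I\gamma-J\eta}\le\vep$.
\item A closed age $\cF$ has the \emph{approximate Ramsey property (ARP)} when for all $X,Y\in\cF$ and $\vep>0$ there is $Z\in\cF$ such that each $1$-Lipschitz map $\Emb(X,Z)\to[0,1]$ has oscillation at most $\vep$ on $\gamma\circ\Emb(X,Y)$ for some $\gamma\in\Emb(Y,Z)$. It has the \emph{(ARP) for vectors} when this holds for $X=\F$.
\end{enumerate}
\end{definition}

A Banach space $E$ is \emph{Fra\"iss\'e} when for all $k$ and $\vep>0$ there is $\delta>0$ with the following property: if $X\in\age(E)$ has dimension $k$ and $\gamma,\eta\in\Emb_\delta(X,E)$, then $\nrm{g\gamma-\eta}\le\vep$ for some $g\in\iso(E)$. We use the following known facts.
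\begin{enumerate}[$\bullet$]
\item The age of an infinite-dimensional Fra\"iss\'e space is an amalgamation class, and separable Fra\"iss\'e spaces with the same age are isometric \cite[Section 2]{FLMT}.
\item The spaces $\G$ and $L_p$, $p\ne4,6,8,\dots$, are Fra\"iss\'e, their isometry groups are extremely amenable, and their ages have the (ARP) \cite{BLLM,FLMT,GP,GM}.
\end{enumerate}

\begin{theorem}\label{t:classes}
The following are equivalent for a closed age $\cF$.
\begin{enumerate}[1)]
\item $\cF$ is the class of all finite-dimensional spaces, or $\cF=\age(L_p)$ with $1\le p<\infty$, $p\ne4,6,8,\dots$.
\item $\cF$ has the (ARP).
\item $\cF$ is an amalgamation class with the (ARP) for vectors.
\item $\cF$ is an amalgamation class that is closed under $\ell_p$-sums for some $1\le p<\infty$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{t:spaces}
The following are equivalent for a separable infinite-dimensional Fra\"iss\'e space $E$.
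\begin{enumerate}[1)]
\item $E$ is isometric to $\G$, or to $L_p$ with $1\le p<\infty$, $p\ne4,6,8,\dots$.
\item $\iso(E)$ is extremely amenable.
\item $\iso(E)$ is amenable.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{t:type}
A separable real Fra\"iss\'e space of trivial type is isometric to $L_1$ or to $\G$.
\end{theorem}

It will be convenient to amalgamate infinite-dimensional spaces. Given a closed age $\cF$, let $\hF$ be the class of all Banach spaces whose age is contained in $\cF$. A seminorm on a vector space is an \emph{$\cF$-seminorm} when its Hausdorff completion belongs to $\hF$. The next lemma is standard.

\begin{lemma}\label{l:basic}
Let $\cF$ be a closed age.
\begin{enumerate}[a)]
\item Pointwise limits of $\cF$-seminorms are $\cF$-seminorms. The class $\hF$ is closed under ultraproducts and under completions of directed unions.
\item $\cF=\age(E)$ for some Banach space $E$. If $\cF$ is proper, then $E$ has finite cotype.
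\item If $\cF$ is an amalgamation class, $X,Y,Z\in\hF$, $\gamma\in\Emb(X,Y)$ and $\eta\in\Emb(X,Z)$, then there are $V\in\hF$, $I\in\Emb(Y,V)$ and $J\in\Emb(Z,V)$ with $I\gamma=J\eta$.
\item If $\cF$ has the (ARP), then it is an amalgamation class.
\end{enumerate}
\end{lemma}

\begin{proof}
Part a) holds because $\cF$ is closed and because, in finite dimensions, pointwise convergence of seminorms is uniform on bounded sets.

For b), choose for each finite set of isometry types in $\cF$ a member of $\cF$ containing them all, and take an ultraproduct. If $E$ has no finite cotype, then it contains every $\ell_\infty^n$ almost isometrically \cite{MP}, so $\cF$ is not proper.

For c), amalgamate finite-dimensional subspaces up to $\vep$, and take an ultraproduct as the subspaces increase and $\vep\to0$.

For d) we argue as in \cite{BLLM}. We may assume that $Y=Z$ and $\vep<1$. Let $V$ witness the (ARP) for $X,Y,\vep$. Color $\xi\in\Emb(X,V)$ by its distance to $\Emb(Y,V)\circ\gamma$, truncated at $1$. This coloring has oscillation at most $\vep$ on some set $J\circ\Emb(X,Y)$. It vanishes at $J\gamma$, so $J\eta$ is within $\vep$ of some $I\gamma$.
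\end{proof}

\subsection{Translates of unconditional sequences}

By an \emph{$\ell_1$-basis} we mean a finite or infinite sequence $(e_i)$ such that $\nrm{\sum a_ie_i}=\sum|a_i|$ for all finitely supported scalars $(a_i)$.

\begin{lemma}\label{l:star}
Let $\cF$ be a proper amalgamation class and $W\in\hF$. If $(e_i)_{i\in\mathbb N}$ and $(e_i+z)_{i\in\mathbb N}$ are both $\ell_1$-bases in $W$, then $z=0$.
\end{lemma}

\begin{proof}
Fix $n$, and start with an $\ell_1$-basis $(f_s^0)_s$ in $W$ indexed by $s\in\{-1,1\}^n$. Suppose that $1\le k\le n$ and that $(f^{k-1}_s)_s$ is an $\ell_1$-basis in some member of $\hF$. Then so is $(s_kf_s^{k-1})_s$. Amalgamate with a copy of $W$, identifying this basis with $2^n$ of the vectors $e_i$. In the amalgam there is a vector $z_k$ of norm $\nrm z$ such that $(s_kf^{k-1}_s+z_k)_s$ is an $\ell_1$-basis. Hence the vectors $f_s^k:=f_s^{k-1}+s_kz_k$ form an $\ell_1$-basis too. After $n$ steps,
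\[
\Big\|\sum_{k=1}^ns_kz_k\Big\|=\nrm{f^n_s-f^0_s}\le2\qquad\text{for all }s\in\{-1,1\}^n.
\]
Since $n$ is arbitrary, the finite cotype in Lemma \ref{l:basic} b) forces $z=0$.
\end{proof}

The following notation allows us to treat both fields together. Let $\T=\{\theta\in\F:|\theta|=1\}$, with Haar probability $d\theta$. Let $\kappa$ be the probability $(1+\re\theta)\,d\theta$. It is invariant under conjugation, and $\beta:=\int\theta\,d\kappa$ is positive. If $\nu$ is a finite positive measure on $\T$, then
\begin{equation}\label{e:conv}
\nu*\kappa\ \text{ has density }\ \zeta\mapsto\nu(\T)+\re\Big(\bar\zeta\int\theta\,d\nu(\theta)\Big).
\end{equation}
For vectors $x,y$ we set
\[
[x,y]:=\int_\T\nrm{x+\theta y}\,d\kappa(\theta),
\]
which is a convex function of $y$. In the real case $\kappa$ is the point mass at $1$ and $[x,y]=\nrm{x+y}$.

\begin{theorem}\label{t:key}
Let $\cF$ be a proper amalgamation class and $W\in\hF$. If $(x_i)_{i\in\mathbb N}$ is a normalized $1$-unconditional sequence in $W$ and $y\in W$, then $\sup_i[x_i,y]\ge1$.
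\end{theorem}

\begin{proof}
Assume that $[x_i,y]\le1-c$ for all $i$, where $c>0$. We shall contradict Lemma \ref{l:star}.

\begin{claim}
In some member of $\hF$ there are a unit vector $h$ and vectors $u_j$ such that $[h,u_j]\le1-c$ for all $j$, and such that for some numbers $\rho_n\uparrow\rho>0$ and all finitely supported scalars $(b_j)$,
\[
\rho_n\sum_{j\ge n}|b_j|\le\Big\|\sum_{j\ge n}b_ju_j\Big\|\le\Big(\rho+\frac1n\Big)\sum_{j\ge n}|b_j|.
\]
\end{claim}

\begin{proof}[Proof of Claim:]
Choose $\theta_{ik}\in\T$ so that the sequences $(\theta_{ik})_k$, $i\in\mathbb N$, are dense in $\T^{\mathbb N}$. For each $k$ the map $x_i\mapsto\theta_{ik}x_i$ is an isometry of the closed span of $(x_i)$. Successive amalgamations give $W'\in\hF$ containing $W$, and $J_k\in\Emb(W,W')$ with $J_k(\theta_{ik}x_i)=x_i$ for all $i$. Put $y_k:=J_ky$. Then $[x_i,\theta_{ik}y_k]=[x_i,y]\le1-c$.

Pass to a countable ultrapower of $W'$. By density, for every $(\theta_k)\in\T^{\mathbb N}$ it contains a unit vector $h$ with $[h,\theta_ky_k]\le1-c$ for all $k$. By convexity,
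\begin{equation}\label{e:descent}
\Big[h,\sum a_ky_k\Big]\le1-c\quad\text{for all finite sums with }\sum|a_k|=1\text{ and }a_k=\theta_k|a_k|.
\end{equation}
In particular such sums have norm at least $c$. So the numbers
\[
\rho_n:=\inf\Big\{\Big\|\sum_{k\ge n}a_ky_k\Big\|:\sum_{k\ge n}|a_k|=1\Big\}
\]
increase to some $\rho\in[c,\nrm y]$. Following James \cite{Jam}, choose successive blocks $u_j$ of $(y_k)$ whose coefficients have $\ell_1$-norm one and such that $\nrm{u_j}\le\rho+1/j$. The two-sided estimate follows. The blocks are disjoint, so a single sequence $(\theta_k)$ matches the signs of all their coefficients, and \eqref{e:descent} provides $h$.
\end{proof}

\begin{claim}
There are $V\in\hF$, a unit vector $v\in V$ and a linear map $S:L_1\to V$ such that $\nrm{Sa}=\rho\nrm a$ for all $a$, $\nrm{v+S\mathbf 1}\le1-c$, and
\begin{equation}\label{e:flip}
\nrm{\lambda v+Sa}=\nrm{-\lambda v+Sa}\qquad\text{whenever }\lambda\in\F\text{ and }\textstyle\int a=0.
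\end{equation}
\end{claim}

\begin{proof}[Proof of Claim:]
Let $\mathcal N$ be the set of $\cF$-seminorms $N$ on $\F\oplus L_1$ such that $N(1,0)=1$, $N(0,a)=\rho\nrm a$ for all $a$, and
\[
\int N(1,\theta a)\,d\kappa(\theta)\le1-c\quad\text{for every probability density }a.
\]
These seminorms are equi-Lipschitz, and $\mathcal N$ is compact for pointwise convergence. It is nonempty, because it contains every cluster point of the sequence
\[
N_n(\lambda,a):=\Big\|\lambda h+\sum_{j=0}^{2^n-1}\Big(\int_{j2^{-n}}^{(j+1)2^{-n}}a\Big)u_{n+j}\Big\|.
\]
Let $\Gamma$ be the group of nonsingular transformations of $[0,1]$. It acts on $L_1$ by positive isometries, and with the resulting strong operator topology it is extremely amenable \cite{GP}. It acts continuously on $\mathcal N$, so it fixes some $N\in\mathcal N$.

For $a\in L_1$ let $\nu_a$ be the image of the measure $|a|\,dt$ under $\sgn a$. We check that $N(\lambda,a)=N(\lambda,a')$ when $\nu_a=\nu_{a'}$. Partition $\T$ into small sets. This approximates $a$ and $a'$ by finite sums $\sum\theta_la_l$ and $\sum\theta_la'_l$, where $\theta_l\in\T$, each of the families $(a_l)$ and $(a'_l)$ is nonnegative and disjointly supported, and $\nrm{a_l}=\nrm{a_l'}>0$. After a small perturbation the supports of each family cover $[0,1]$. The measures $a_l\,dt$ and $a_l'\,dt$ are isomorphic, so some element of $\Gamma$ maps every $a_l$ to $a'_l$. The assertion follows from the invariance and continuity of $N$.

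Identify $[0,1]$ with $([0,1]\times\T,dt\otimes\kappa)$ as measure spaces. Then $\iota a(t,\theta):=\theta a(t)$ defines an isometric embedding $\iota:L_1\to L_1$ with $\nu_{\iota a}=\nu_a*\kappa$. Let $V$ be the Hausdorff completion of $N$, and put $v:=(1,0)$ and $Sa:=(0,\iota a)$. If $\int a=0$, then $\nu_{\iota a}=\nu_{-\iota a}$ by \eqref{e:conv}. This gives \eqref{e:flip}.

Finally, $\iota\mathbf 1$ is a limit of sums $\sum\kappa(B_l)\theta_la_l$, where $(B_l)$ is a fine partition of $\T$, $\theta_l\in B_l$, and the $a_l$ are probability densities. Since $N(1,\theta_la_l)=N(1,\theta_l\mathbf 1)$, convexity yields $N(1,\iota\mathbf 1)\le\int N(1,\theta\mathbf 1)\,d\kappa\le1-c$.
\end{proof}

By \eqref{e:flip}, the map $\lambda v+Sa\mapsto-\lambda v+Sa$, where $\int a=0$, is a well-defined isometry of a subspace of $V$. Amalgamate two copies of $V$ along it. We obtain isometric embeddings $I,J$ of $V$ into a member of $\hF$ such that $Iv=-Jv$, and $ISa=JSa$ whenever $\int a=0$. So the vector $z:=JSa-ISa$ is the same for all probability densities $a$. It is not zero, because
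\[
\nrm{2Iv-z}=\nrm{I(v+S\mathbf 1)-J(v+S\mathbf 1)}\le2-2c.
\]
Take disjointly supported densities $a_i$ and put $e_i:=ISa_i/\rho$. Then $e_i+z/\rho=JSa_i/\rho$. Thus $(e_i)$ and $(e_i+z/\rho)$ are both $\ell_1$-bases, contrary to Lemma \ref{l:star}.
\end{proof}

\subsection{Even exponents}

For $p=4,6,8,\dots$ the norm of $L_p$ depends on finitely many moments only, and this is why $L_p$ is not homogeneous \cite{Rud,Lus}. Combined with Theorem \ref{t:key}, the same phenomenon gives more.

\begin{corollary}\label{c:even}
Let $p\in\{4,6,8,\dots\}$. No proper amalgamation class contains $\age(L_p)$. Hence $\G$ is the only separable Fra\"iss\'e space in which $\ell_p$ is finitely representable.
\end{corollary}

\begin{proof}
Let $m$ be the uniform probability on the unit ball of $\F$. View $\F$ as a real vector space, and let $\mathcal P$ be the span of the real homogeneous polynomials of degrees $0,1,\dots,p-2$ and $p$. The polynomial $Q(z)=|z|^{p-2}\re z$ is not in $\mathcal P$. Let $\psi$ be its component orthogonal to $\mathcal P$ in $L_2(m)$. For small $\vep>0$, let $\xi_i\in L_p$ be independent with law $(1-\vep\psi)m$. Then $\E P(\xi_i)=\int P\,dm$ for $P\in\mathcal P$, while $\E Q(\xi_i)<0$.

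The function $|\sum a_i\xi_i|^p$ is a sum of products $\prod P_i(\xi_i)$ of homogeneous polynomials whose degrees add up to $p$. If one factor has degree $p-1$, then another has degree $1$, and its mean is zero for both laws. So $\E|\sum a_i\xi_i|^p$ is the same as for the law $m$, and $(\xi_i)$ is $1$-unconditional. On the other hand, the derivative of $\int\E|\xi_i+t\theta|^p\,d\kappa(\theta)$ at $t=0$ is $p\beta\,\E Q(\xi_i)<0$. Hence $[\xi_i,t\mathbf 1]<\nrm{\xi_i}$ for small $t>0$, and neither side depends on $i$. Now apply Theorem \ref{t:key}.
\end{proof}

\section{Amalgamation classes closed under $\ell_p$-sums}\label{s:sums}

This section is devoted to the following characterization of $L_p$.

\begin{theorem}\label{t:sums}
Let $1\le p<\infty$, and let $\cF$ be a proper amalgamation class that is closed under $\ell_p$-sums. Then $p\ne4,6,8,\dots$ and $\cF=\age(L_p)$.
\end{theorem}

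We fix $p$ and put $\chi(z):=|z|^{p-1}\sgn z$ for $z\in\F$, with $\chi(0)=0$. For vectors $a,v$ of a Banach space let
\[
d(a;v):=\lim_{t\downarrow0}\frac{\nrm{a+tv}^p-\nrm a^p}{pt}.
\]
This is a sublinear function of $v$. It satisfies $|d(a;v)|\le\nrm a^{p-1}\nrm v$ for $a\neq 0$, and $d(t\theta a;v)=t^{p-1}d(a;\bar\theta v)$ for $t>0$ and $\theta\in\T$. Note also that if $\cF$ is closed under $\ell_p$-sums, then $L_p(\mu;W)\in\hF$ for all $W\in\hF$, by the density of simple functions.

\subsection{One-dimensional extensions of $L_p$}

In the real case the next proposition says that $L$ is $1$-complemented in $L+\R y$. The second alternative in its hypothesis will be used in Section \ref{s:type}.

\begin{proposition}\label{p:ext}
Let $\cF$ be a proper amalgamation class. Suppose that $\cF$ is closed under $\ell_p$-sums, or else that $p=1$ and $\cF$ contains every $\ell_1^n$. Let $L=L_p(\mu)$ be a subspace of $W\in\hF$, and let $y\in W$. Then there is $y'\in L$ such that
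\begin{equation}\label{e:ext}
\nrm{x+y'}^p\le\int\nrm{x+\theta y}^p\,d(\kappa*\kappa)(\theta)\qquad\text{for all }x\in L.
\end{equation}
\end{proposition}

\begin{proof}
It suffices to treat $L=\ell_p^m$. Indeed, \eqref{e:ext} says that $y'$ lies in a family of closed balls, and it is enough to consider simple functions $x$. Finitely many of these lie in a copy of $\ell_p^m$, so the balls have the finite intersection property. The corresponding balls of $L^{**}$ then have a common point, and $L$ is $1$-complemented in $L^{**}$.

For $a\in\ell_p^m$ put
\[
D_1(a):=\int d(a;\theta y)\,d\kappa(\theta),\qquad D_2(a):=\int d(a;\theta y)\,d(\kappa*\kappa)(\theta)=\int D_1(\theta a)\,d\kappa(\theta).
\]

\begin{claim}\label{cl:marg}
Let $\pi$ be a finite positive measure on $\ell_p^m$ with compact support. If each of its $m$ coordinate marginals is $\T$-invariant, then $\int D_1\,d\pi\ge0$.
\end{claim}

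\begin{proof}[Proof of Claim:]
For every probability space $\Omega$ there is a contraction $R$ from $L_p(\Omega;W)$ into a member of $\hF$ that is isometric on $L_p(\Omega;\ell_p^m)$. Under the first hypothesis we take the identity. Under the second, suppose first that $\Omega$ has $n$ points. Amalgamate $\ell_1^n(\ell_1^m)\in\cF$ with a copy of $W$ along each of its $n$ summands. The sum of the $n$ embeddings of $W$ is a contraction on $\ell_1^n(W)$, as required. For general $\Omega$, compose these maps with the conditional expectations onto finite subalgebras and take an ultraproduct.

Suppose now that $\int D_1\,d\pi<0$. We may assume that $\pi$ is a probability. It is not concentrated at $0$, since $D_1(0)\ge0$. Let $\xi_i\in L_p(\Omega;\ell_p^m)$, $i\in\mathbb N$, be independent with law $\pi$. The quantity
\[
\Big\|\sum_ic_i\xi_i\Big\|^p=\sum_{l=1}^m\E\Big|\sum_ic_i\xi_i(l)\Big|^p
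\]
involves only the marginals of $\pi$, so $(\xi_i)$ is $1$-unconditional. Regarding $y$ as a constant function, we have
\[
\int\nrm{\xi_i+t\theta y}^p\,d\kappa(\theta)=\nrm{\xi_i}^p+pt\int D_1\,d\pi+o(t)\qquad(t\downarrow0),
\]
and none of these terms depends on $i$. By H\"older's inequality, $\sup_i[R\xi_i,tRy]<\nrm{R\xi_1}$ for small $t>0$. This contradicts Theorem \ref{t:key}.
\end{proof}

Let $A$ be the set of vectors of $\ell_p^m$ with no zero coordinate. We apply $\chi$ to vectors coordinatewise.

\begin{claim}\label{cl:dep}
If $a_1,\dots,a_r\in A$, $c_j\ge0$ and $\sum c_j\chi(a_j)=0$, then $\sum c_jD_2(a_j)\ge0$.
\end{claim}

\begin{proof}[Proof of Claim:]
Choose $M>1$ with $1/M\le|a_j(l)|\le M$ for all $j,l$. For $\Lambda>M^2$ consider the positive measure
\[
\pi:=\sum_jc_j\int_1^\Lambda\!\int_\T\delta_{t\theta a_j}\,d\kappa(\theta)\,\frac{dt}{t^p},\qquad\text{for which}\qquad\int D_1\,d\pi=\log\Lambda\cdot\sum_jc_jD_2(a_j).
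\]
Write scalars as $s\zeta$ with $s>0$ and $\zeta\in\T$. With respect to $s^{-p}\,ds\,d\zeta$, the $l$-th marginal of $\pi$ has density
\[
f_l(s,\zeta)=\sum_jc_j\Big(|a_j(l)|^{p-1}+\re\big(\bar\zeta\,\chi(a_j(l))\big)\Big)\mathbf 1_{[\,|a_j(l)|,\ \Lambda|a_j(l)|\,]}(s).
\]
It is bounded by a constant $C$ that does not depend on $\Lambda$. Outside $B:=[1/M,M]\cup[\Lambda/M,\Lambda M]$ the indicators are all $0$ or all $1$. So, by the hypothesis, $f_l$ does not depend on $\zeta$ there.

For each $l$, add to $\pi$ the measure on the $l$-th coordinate axis with density $(C-f_l)\mathbf 1_B(s)$. This makes the $l$-th marginal invariant, and it changes the other marginals only at $0$. The integral of $|D_1|$ against it is at most $C\nrm y\int_Bds/s=4C\nrm y\log M$. Claim \ref{cl:marg} now gives
\[
\log\Lambda\cdot\sum_jc_jD_2(a_j)+4mC\nrm y\log M\ge0,
\]
and we let $\Lambda\to\infty$.
\end{proof}

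For $u\in\F^m$ let $q(u)$ be the infimum of $\sum c_jD_2(a_j)$ over all representations $u=\sum c_j\chi(a_j)$ with $a_j\in A$ and $c_j\ge0$. Such representations exist, and Claim \ref{cl:dep} shows that $q$ is finite. It is sublinear, so it dominates a real-linear functional $u\mapsto\re\sum_l\overline{u(l)}\,y'(l)$. Taking $u=\chi(a)$ we get $d(a;y')\le D_2(a)$ for $a\in A$. By convexity and sublinearity,
\[
\nrm{a-y'+\theta y}^p\ge\nrm a^p+p\big(d(a;\theta y)-d(a;y')\big).
\]
Integrating against $\kappa*\kappa$ gives \eqref{e:ext} for $x=a-y'$. Since $A$ is dense, the proof is complete.
\end{proof}

\begin{corollary}\label{c:deriv}
Let $\cF$ be as in Theorem \ref{t:sums}, and let $V\in\hF$, $I\in\Emb(H,V)$, $J\in\Emb(H,L_p(\mu))$ and $y\in V$. Suppose that for each nonzero $x\in H$ the map $t\in\F\mapsto\nrm{Ix+ty}^p$ is real-differentiable at $0$. Then there is $y'\in L_p(\mu)$ such that
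\[
d(Ix;y)=\re\int\overline{\chi(Jx)}\,y'\,d\mu\qquad\text{for all nonzero }x\in H.
\]
\end{corollary}

\begin{proof}
Amalgamate $V$ and $L_p(\mu)$ over $H$, and take $y'$ as in \eqref{e:ext}. For real $t$, convexity and homogeneity give
\begin{align*}
\nrm x^p+pt\re\int\overline{\chi(Jx)}\,y'\,d\mu\le\nrm{Jx+ty'}^p&\le\int\nrm{Ix+t\theta y}^p\,d(\kappa*\kappa)(\theta)\\
&=\nrm x^p+pt\beta^2d(Ix;y)+o(t).
\end{align*}
Both signs of $t$ are allowed, so $y'/\beta^2$ is as required.
\end{proof}

\subsection{The $p$-cosine transform}

Let $\Sp$ be the unit sphere of $\ell_2^n$, with invariant probability $\sigma$, and let $K:=\iso(\ell_2^n)$. The inner product is linear in its first variable. A continuous function on $\Sp$ is \emph{$K$-finite} when its $K$-translates span a finite-dimensional space. Such functions are smooth. The following uniqueness facts are classical (compare \cite{Ney,Rud}). We include a proof in the form that we need.

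\begin{lemma}\label{l:cos}
Suppose that $p$ is not an even integer.
\begin{enumerate}[a)]
\item A $\T$-invariant real measure $\nu$ on $\Sp$ is determined by the function $x\mapsto\int|\langle x,u\rangle|^p\,d\nu(u)$.
\item Every real, $\T$-invariant, $K$-finite function on $\Sp$ has the form $x\mapsto\int|\langle x,u\rangle|^p\varphi(u)\,d\sigma(u)$, with $\varphi$ real, continuous and $\T$-invariant.
\item If $\psi\in L_1(\sigma)$ and $\re\int\overline{\chi(\langle x,u\rangle)}\,\psi(u)\,d\sigma(u)=0$ for all $x$, then $\tilde\psi(u):=\int\theta\,\psi(\theta u)\,d\theta$ vanishes almost everywhere.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $x\cdot u=\re\langle x,u\rangle$. Let $H_k$ be the monic Hermite polynomials, let $g$ be a standard real Gaussian variable, and put $\alpha_k:=\E|g|^pH_k(g)$. Integration by parts gives $p\,\E\chi(g)H_k(g)=\alpha_{k+1}$. Together with $gH_k=H_{k+1}+kH_{k-1}$, this yields $\alpha_{k+2}=(p-k)\alpha_k$. So $\alpha_k\ne0$ for all even $k$.

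If $G$ is a standard Gaussian vector in the real Euclidean space $\F^n$ and $u,v\in\Sp$, then
\[
\E\,|G\cdot u|^pH_k(G\cdot v)=\alpha_k(u\cdot v)^k,\qquad p\,\E\,\chi(G\cdot u)H_k(G\cdot v)=\alpha_{k+1}(u\cdot v)^k.
\]
Thus an even measure on $\Sp$ that annihilates all the functions $|x\cdot u|^p$ annihilates all polynomials, and is zero. The same holds for an odd measure that annihilates all the functions $\chi(x\cdot u)$.

There is $b>0$ such that $\int|\re(\bar\theta z)|^p\,d\theta=b|z|^p$ for all $z\in\F$, and a) follows. The transform in b) is therefore injective on $\T$-invariant functions. It commutes with $K$, so it maps each isotypic component of the space of such functions into itself. These components are finite-dimensional, so each is mapped onto itself. This proves b).

In c), the integral is unchanged when $\psi$ is replaced by $\tilde\psi$, and $\tilde\psi(\theta u)=\bar\theta\tilde\psi(u)$. Differentiating the identity that defines $b$ gives
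\[
\int\chi(\re(\bar\theta z))\re(\bar\theta z')\,d\theta=b\re\big(\overline{\chi(z)}z'\big).
\]
Take $z=\langle x,u\rangle$ and $z'=\tilde\psi(u)$, and integrate in $u$. We find $\int\chi(x\cdot u)\re\tilde\psi(u)\,d\sigma(u)=0$ for all $x$. Since $\re\tilde\psi$ is odd, it vanishes. By equivariance, so does $\tilde\psi$.
\end{proof}

\subsection{Embedding into $L_p$}

\begin{proof}[Proof of Theorem \ref{t:sums}]
The class $\cF$ contains every $\ell_p^n$, hence it contains $\age(L_p)$. By Corollary \ref{c:even}, $p\ne4,6,8,\dots$.

Let $X=(\F^n,\nrm\cdot)\in\cF$. Let $w\ge0$ be a polynomial in the real and imaginary parts of the entries of $g\in K$, with $\int_Kw\,dg=1$. Put
\[
\Phi(x):=\int_K\nrm{gx}^p\,w(g)\,dg,\qquad Y:=(\F^n,\Phi^{1/p}).
\]
The space $Y$ embeds into $L_p(w\,dg;X)$, so $Y\in\cF$. The restriction of $\Phi$ to $\Sp$ is $K$-finite, so $\Phi$ is smooth away from $0$. As $w$ concentrates at the identity, $Y$ tends to $X$. Since $\age(L_p)$ is closed, it is enough to show that $Y\in\age(L_p)$.

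Suppose first that $p\ne2$. By Lemma \ref{l:cos} b),
\[
\Phi(x)=\int|\langle x,u\rangle|^p\varphi(u)\,d\sigma(u)
\]
for a continuous $\T$-invariant function $\varphi=\varphi^+-\varphi^-$. We prove that $\varphi\ge0$. The maps
\[
Ix:=(x,\langle x,\cdot\rangle)\in Y\oplus_pL_p(\varphi^-\sigma),\qquad Jx:=\langle x,\cdot\rangle\in L_p(\varphi^+\sigma)
\]
induce the same norm on $\F^n$. Fix $v\in\F^n$ and let $y:=(v,0)$. For $x\ne0$, differentiation under the integral sign gives
\[
d(Ix;y)=\re\int\overline{\chi(\langle x,u\rangle)}\,\langle v,u\rangle\varphi(u)\,d\sigma(u).
\]
Let $y'\in L_p(\varphi^+\sigma)$ be given by Corollary \ref{c:deriv}. Then $\psi:=\langle v,\cdot\rangle\varphi-y'\varphi^+$ satisfies the hypothesis of Lemma \ref{l:cos} c), so $\tilde\psi=0$. On the $\T$-invariant open set $\{\varphi<0\}$ we have $\tilde\psi=\langle v,\cdot\rangle\varphi$. As $v$ is arbitrary, this set is empty. Hence $J$ embeds $Y$ isometrically into $L_p(\varphi\sigma)$.

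Suppose now that $p=2$. Define $I:\F^n\to L_2(K;Y)$ by $Ix(g):=gx$. The norm $\nrm{Ix}$ is $K$-invariant, hence Euclidean, so we may apply Corollary \ref{c:deriv}. We do so with $y(g):=f(g)gv$, where $v\in\F^n$ and $f$ is a continuous real function on $K$. Since $\chi(z)=z$, we find that
\[
2\,d(Ix;y)=\int_Kf(g)\,\Phi'(gx)(gv)\,dg
\]
is a real-linear function of $x$. Letting $f$ concentrate at the identity shows that $\Phi'(x)(v)$ is real-linear in $x$. Thus $\Phi(x)=\frac12\Phi'(x)(x)$ satisfies the parallelogram law, and $Y$ is Euclidean.
\end{proof}

\section{The Ramsey property and amenability}\label{s:ramsey}

Here we show that the (ARP) for vectors and amenability each imply closure under $\ell_p$-sums for some $p$. We then deduce Theorems \ref{t:classes} and \ref{t:spaces}.

\subsection{Random embeddings and $\ell_p$-sums}

\begin{definition}
A Banach space $E$ is \emph{balanced} when for every finite-dimensional $X\subseteq E$ and every $\vep>0$ there is a random element $\gamma$ of $\Emb(X,E)$, taking finitely many values, such that
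\[
|\E f(\gamma x)-\E f(\gamma x')|\le\vep
\]
for all unit vectors $x,x'\in X$ and all $1$-Lipschitz functions $f:E\to\R$.
\end{definition}

The proof of the next lemma is a version of Day's convexity argument.

\begin{lemma}\label{l:bal}
A Banach space $E$ is balanced in each of the following cases.
\begin{enumerate}[a)]
\item $\age(E)$ is a closed age with the (ARP) for vectors.
\item $\iso(E)$ is amenable and has a dense orbit in the unit sphere of $E$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $x_0,\dots,x_r$ be an $\vep$-net of the unit sphere of $X$. We claim that, for all $1$-Lipschitz functions $f_1,\dots,f_r$ on $E$ vanishing at $0$,
\begin{equation}\label{e:inf}
\inf_{\gamma\in\Emb(X,E)}\ \sum_{j=1}^r\big(f_j(\gamma x_j)-f_j(\gamma x_0)\big)\le0.
\end{equation}
In case a), $r$ successive applications of the hypothesis give $\gamma$ such that every $f_j$ has arbitrarily small oscillation on the unit sphere of $\gamma X$.

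In case b), consider the pointwise closed convex hull of the $\iso(E)$-orbit of $(f_j)_j$. It is compact, and the action on it is continuous and affine. So it contains a fixed point $(\bar f_j)_j$, and each $\bar f_j$ is constant on the unit sphere. The infimum in \eqref{e:inf} is at most $\sum_j(\bar f_j(x_j)-\bar f_j(x_0))=0$.

Let $\mathcal A$ be the Arens--Eells space of $E$, whose dual is the space of real Lipschitz functions vanishing at $0$. By \eqref{e:inf} and the Hahn--Banach theorem, $0$ is in the closed convex hull of the points $(\delta_{\gamma x_j}-\delta_{\gamma x_0})_j$ of $\mathcal A^r$. A convex combination whose components have norm at most $\vep$ is a random embedding as in the definition, with $4\vep$ in place of $\vep$.
\end{proof}

We shall use two known results. The first is Krivine's theorem \cite{Kri}: for every normalized $1$-unconditional sequence there is $p\in[1,\infty]$ such that, for all $M$ and $\eta>0$, some $M$ disjoint normalized blocks are $(1+\eta)$-equivalent to the basis of $\ell_p^M$. The second is a bound of Klein and Rio \cite[Corollary 1.1]{KR}: if $V_1,\dots,V_n$ are independent centered random vectors of norm at most $\delta$ in a finite-dimensional normed space, then
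\begin{equation}\label{e:KR}
\operatorname{Var}\Big\|\sum_iV_i\Big\|\le\sup_{\nrm\phi\le1}\sum_i\E|\phi(V_i)|^2+2\delta\,\E\Big\|\sum_iV_i\Big\|.
\end{equation}

\begin{proposition}\label{p:sums}
Suppose that $E$ is balanced and that $\cF=\age(E)$ is a proper closed age. Then $\cF$ is closed under $\ell_p$-sums for some $1\le p<\infty$.
\end{proposition}

\begin{proof}
Let $\alpha$ range over the directed set of pairs $(X,\vep)$, and let $\gamma^\alpha$ be the corresponding random embedding. Multiplying by an independent sign, we may assume that $\gamma^\alpha$ is symmetric. Let $\gamma_1^\alpha,\gamma_2^\alpha,\dots$ be independent copies of it. Limits in $\alpha$ are taken along an ultrafilter that refines the order filter.

Fix a unit vector $x_0$. For finitely supported real sequences $a$ put
\[
U(a):=\lim_\alpha\E\Big\|\sum_ia_i\gamma_i^\alpha x_0\Big\|.
\]
This is a norm for which the unit vectors are normalized and $1$-unconditional. Replacing one summand at a time, conditionally on the others, we obtain
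\begin{equation}\label{e:U}
\lim_\alpha\E\Big\|\sum_{i\le n}\gamma^\alpha_ix_i\Big\|=U(\nrm{x_1},\dots,\nrm{x_n})\qquad\text{for all }x_1,\dots,x_n\in E.
\end{equation}
We also have
\begin{equation}\label{e:weak}
\lim_\alpha\sup_{\nrm\phi\le1}\E|\phi(\gamma^\alpha x)|=0\qquad\text{for all }x\in E.
\end{equation}
Indeed, for every $N$, Dvoretzky's theorem gives unit vectors $e_1,\dots,e_N\in E$ with $\nrm{\sum t_le_l}\le2(\sum|t_l|^2)^{1/2}$. Then $\sum_l|\phi(\gamma^\alpha e_l)|\le2\sqrt N$. As $|\phi|$ is $1$-Lipschitz, the limit in \eqref{e:weak} is at most $2\nrm x/\sqrt N$.

By Lemma \ref{l:basic} b), $E$ has cotype $q<\infty$. So there is $c>0$ such that independent symmetric vectors $S_j$ in $E$ satisfy
\[
\E\Big\|\sum_jS_j\Big\|\ge c\,\E\Big(\sum_j\nrm{S_j}^q\Big)^{1/q}\ge c\Big(\sum_j(\E\nrm{S_j})^q\Big)^{1/q}.
\]
Therefore $U$ has a lower $q$-estimate on disjoint blocks, and the exponent $p$ that Krivine's theorem gives for $U$ is finite.

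Let $0<\delta<1$. Take $2M$ blocks as in Krivine's theorem, with $M$ large and $\eta$ small. Add them in two groups of $M$, and divide by $M^{1/p}$. This gives disjointly supported sequences $a,b$, with all coefficients at most $\delta$ in modulus, such that
\[
\big|U(sa+tb)-(s^p+t^p)^{1/p}\big|\le\delta\qquad\text{for }0\le s,t\le1.
\]
Now let $X\subseteq E$ be finite-dimensional, and let $D$ be a finite subset of the unit ball of $X\oplus_pX$. Define a random linear map from $X\oplus_pX$ to $E$ by
\[
T^\alpha(x,x'):=\sum_i\gamma_i^\alpha(a_ix+b_ix').
\]
By \eqref{e:U}, \eqref{e:weak} and \eqref{e:KR}, there is $\alpha$ such that for all $w\in D$,
\[
\big|\E\nrm{T^\alpha w}-\nrm w\big|\le2\delta\qquad\text{and}\qquad\operatorname{Var}\nrm{T^\alpha w}\le7\delta.
\]
By Chebyshev's inequality some value $T$ of $T^\alpha$ satisfies $|\nrm{Tw}-\nrm w|\le2\delta+(8\delta|D|)^{1/2}$ for all $w\in D$. Since $D$ and $\delta$ are arbitrary, the norm of $X\oplus_pX$ is a pointwise limit of $\cF$-seminorms. So $X\oplus_pX\in\cF$. Any two members of $\cF$ embed into a single $X$, and the proposition follows.
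\end{proof}

\subsection{The classification}

\begin{proof}[Proof of Theorem \ref{t:classes}]
The implication from \textit{1)} to \textit{2)} was recalled in Section \ref{s:amalg}, and \textit{2)} implies \textit{3)} by Lemma \ref{l:basic} d). The class of all spaces satisfies both \textit{4)} and \textit{1)}, so for the remaining implications we may assume that $\cF$ is proper. Write $\cF=\age(E)$. If \textit{3)} holds, then $E$ is balanced by Lemma \ref{l:bal} a), and Proposition \ref{p:sums} gives \textit{4)}. Finally, \textit{4)} implies \textit{1)} by Theorem \ref{t:sums}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:spaces}]
Only the implication from \textit{3)} to \textit{1)} is new. The orbits of $\iso(E)$ in the unit sphere are dense, so $E$ is balanced by Lemma \ref{l:bal} b). If the amalgamation class $\age(E)$ is proper, then Proposition \ref{p:sums} and Theorem \ref{t:sums} show that it equals $\age(L_p)$ for some $p\ne4,6,8,\dots$. Otherwise it equals $\age(\G)$. In both cases the age determines $E$ up to isometry.
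\end{proof}

\subsection{The stable Ramsey property}

Following \cite{BLLM}, a closed age has the \emph{stable amalgamation property} when there is a function $\varpi$, with $\varpi(\delta)\to0$ as $\delta\to0$, such that any $\gamma\in\Emb_\delta(X,Y)$ and $\eta\in\Emb_\delta(X,Z)$ can be amalgamated in the class with $\nrm{I\gamma-J\eta}\le\varpi(\delta)+\vep$, for every $\vep>0$. The point is that $\varpi$ does not depend on the dimension. It is shown there that the \emph{stable approximate Ramsey property (SRP)} is equivalent to the conjunction of this property and the (ARP). A \emph{stable Fra\"iss\'e} space is a Fra\"iss\'e space for which $\delta$ can be chosen independently of $k$. Its age has the stable amalgamation property.

\begin{theorem}
The only closed ages with the (SRP) are the class of Euclidean spaces and the class of all finite-dimensional spaces. The only separable infinite-dimensional stable Fra\"iss\'e spaces with an amenable isometry group are $\ell_2$ and $\G$.
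\end{theorem}

\begin{proof}
These classes and spaces are known to have the stated properties \cite{BLLM,FLMT}. By Theorems \ref{t:classes} and \ref{t:spaces}, it remains to show that $\age(L_p)$ fails the stable amalgamation property when $p$ is not an even integer.

Suppose otherwise, and fix $\delta>0$ with $\varpi(\delta)<1/4$. By \cite{FLM} there is $C$ such that, for every $n$, the set $\Emb_\delta(\ell_2^n,\ell_p^N)$ is nonempty for some $N\le Cn^{\max(1,p/2)}$. Amalgamate one of its elements with the identity of $\ell_2^n$. We get linear maps $J,T:\ell_2^n\to L_p$ such that $J$ is isometric, $\nrm{J-T}\le1/4$, and the range of $T$ lies in an isometric copy of $\ell_p^N$. Such a copy is spanned by $N$ disjointly supported functions \cite{Lam}.

Write $Jx=\langle x,u(\cdot)\rangle$ and $Tx=\langle x,v(\cdot)\rangle$. Then $v$ takes its values in a union of $N$ one-dimensional subspaces. Averaging $\nrm{Jx-Tx}^p\le4^{-p}\nrm{Jx}^p$ over $x\in\Sp$ gives
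\[
\int\nrm{u-v}_2^p\,dt\le4^{-p}\int\nrm u_2^p\,dt.
\]
Let $P$ be the probability proportional to $\nrm u_2^p\,dt$. By Markov's inequality, $\nrm{u-v}_2\le\nrm u_2/2$ with $P$-probability at least $1/2$.

Let $\nu$ be the law of $\theta u/\nrm u_2$ under $P\otimes d\theta$. Since $J$ is isometric, $\int|\langle x,w\rangle|^p\,d\nu(w)$ is constant for $x\in\Sp$. So $\nu=\sigma$ by Lemma \ref{l:cos} a). Thus at least half of $\Sp$ lies within distance $1/2$ of $N$ one-dimensional subspaces. Each of them accounts for a measure that is exponentially small in $n$, which is impossible for large $n$.
\end{proof}

\section{Fra\"iss\'e spaces of trivial type}\label{s:type}

In this section the scalars are real, $p=1$, and $\cF$ is a proper amalgamation class that contains every $\ell_1^n$. We prove, with no Ramsey hypothesis, that $\cF$ is closed under $\ell_1$-sums. The additional ingredient is that every real two-dimensional space embeds isometrically into $L_1$ \cite{Lin}.

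\begin{lemma}\label{l:plane}
Let $W\in\hF$, let $\Pi\subseteq W$ be a subspace of dimension at most $2$, and let $e\in W$. There is a contraction $T:\Pi+\R e\to L_1$ that is isometric on $\Pi$.
\end{lemma}

\begin{proof}
We may assume that $e\notin\Pi$. Embed $\Pi$ into $L_1\in\hF$, and amalgamate $L_1$ and $W$ over $\Pi$. Proposition \ref{p:ext} gives $e'\in L_1$ with $\nrm{x+e'}\le\nrm{x+e}$ for all $x\in\Pi$. Put $T(x+te):=x+te'$.
\end{proof}

For a nonzero vector $x$ let $\Delta(x;v):=\frac12\big(d(x;v)+d(x;-v)\big)$. This is a seminorm in $v$, and it vanishes exactly in the directions in which the norm is differentiable at $x$. In $L_1$ one has $\Delta(x;v)=\int_{\{x=0\}}|v|$.

\begin{lemma}\label{l:her}
Let $(x,e)$ be an $\ell_1$-basis in $W\in\hF$. If $w\in W$ and $\Delta(x;w)=0$, then $\nrm{w+e}=\nrm w+1$.
\end{lemma}

\begin{proof}
Fix $t>0$, and apply Lemma \ref{l:plane} to $\Pi:=\operatorname{span}\{x,w+te\}$ and $e$. Let $B:=\{Tx=0\}$. Since $T$ is a contraction and $\nrm{Tx}=\nrm x$, we have $\int_B|Tv|\le\Delta(x;v)$ for all $v\in\Pi+\R e$, with equality when $v\in\Pi$. Taking $v=w$ shows that $Tw$ vanishes on $B$. Taking $v=w+te$ then gives
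\[
t\int_B|Te|=\Delta(x;w+te)=t\,\Delta(x;e)=t.
\]
So $Te$ has norm one and is supported in $B$. In particular $Tw$ and $Te$ are disjoint, and
\[
\nrm{w+e}\ge\nrm{Tw}+1=\nrm{T(w+te)}+1-t=\nrm{w+te}+1-t\ge\nrm w+1-2t.
\]
Now let $t\to0$.
\end{proof}

\begin{proposition}\label{p:l1}
The only proper amalgamation class of real spaces that contains every $\ell_1^n$ is $\age(L_1)$.
\end{proposition}

\begin{proof}
Let $X\in\cF$ be nonzero, and let $x$ be a smooth point of its unit sphere. Amalgamate $\ell_1^2$ with two copies $X_1,X_2$ of $X$, so that the copies $x_1,x_2$ of $x$ become the basis of $\ell_1^2$. Let $w\in X_1$ be a unit vector. By Lemma \ref{l:her}, applied to $(x_1,x_2)$ and the multiples of $w$, the pair $(x_2,w)$ is an $\ell_1$-basis. Applying the lemma to this pair gives $\nrm{w'+w}=\nrm{w'}+1$ for all $w'\in X_2$. Hence $X_1+X_2$ is isometric to $X\oplus_1X$. So $\cF$ is closed under $\ell_1$-sums, and Theorem \ref{t:sums} applies.
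\end{proof}

\begin{proof}[Proof of Theorem \ref{t:type}]
A space of trivial type contains every $\ell_1^n$ almost isometrically \cite{MP}. If it is Fra\"iss\'e, then its age is an amalgamation class that contains every $\ell_1^n$. By Proposition \ref{p:l1} this age is $\age(L_1)$ or $\age(\G)$, and it determines the space.
\end{proof}

\end{document}
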